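\documentclass{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb,hyperref}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\USp}{USp}
\DeclareMathOperator{\vol}{vol}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qlb}{\overline{\mathbb{Q}}_\ell}
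\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\reg}{\mathrm{reg}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title[Katz--Sarnak equidistribution for cusp forms]{Katz--Sarnak equidistribution\\ for unramified cusp forms on $\PGL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a curve over $\F_q$ and $r$ a nontrivial irreducible representation of $\SL_n$. Under an explicit largeness assumption on the genus, we determine the limiting distribution, as $m\to\infty$, of the zeros of $L(s,\pi,r)$ when $\pi$ runs over all everywhere unramified cuspidal representations of $\PGL_n$ over $\F_{q^m}(X)$. It is the eigenvalue distribution of a special unitary, special orthogonal or symplectic group, as the Katz--Sarnak philosophy predicts, and representations which are neither isomorphic nor dual give independent $L$-functions. A concentration of $L^2$-mass lets us replace a Poincar\'e series by an intersection complex, and so realize Weyl sums as Frobenius traces on multiplicity spaces. A single Hecke eigensheaf then lets us deduce all moments from those of order at most eight. As applications we obtain all integral moments of central values and nonvanishing with density one.
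\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The zeros of a family of $L$-functions are expected to behave like the eigenvalues of a random matrix in a compact classical group. The main evidence comes from function fields, where Katz and Sarnak \cite{KS99} proved such laws by first letting the constant field grow and then the conductor. Their families are parametrized by algebraic varieties, and the classical group is a monodromy group to which Deligne's equidistribution theorem \cite{Del80} applies.

The other basic kind of family consists of \emph{all} cusp forms of given level on a given group. These are the harmonic families of Sarnak--Shin--Templier \cite{SST16}, who predict their symmetry types. They have no parameter variety and no evident monodromy group. Over number fields the prediction has been checked for test functions of restricted Fourier support \cite{ILS00,ST16}. Over function fields, full equidistribution in the large field limit is known for families of characters, and of twists of a fixed sheaf by characters, through work of Katz \cite{Kat12,Kat13}, Sawin \cite{Saw18} and Forey--Fres\'an--Kowalski \cite{FFK21}. These are the results closest to ours. All of them use the fact that the family is the character group of a commutative algebraic group. In higher rank, Drinfeld \cite{Dri81} and Yu \cite{Yu23} counted the unramified cusp forms, and Sawin--Templier \cite{ST21} studied Satake parameters in families over growing constant fields. To our knowledge, equidistribution of the zeros in the large field limit was not known for a harmonic family on a semisimple group, even for standard $L$-functions on $\PGL_2$.

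In this paper we prove it in level one for $\PGL_n$, for every $n\geq2$ and every Langlands $L$-function, once the genus is large enough. Let $X$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$. Put $Q=q^m$, and let $\Pi_m$ be the finite set of everywhere unramified cuspidal representations of $\PGL_n$ over $\F_Q(X)$. By L.~Lafforgue, each $\pi\in\Pi_m$ has a parameter $\sigma_\pi$, which is an $\SL_n$-local system. Let $r$ be a nontrivial irreducible representation of $\SL_n$. If $r(\sigma_\pi)$ is geometrically irreducible, then
\[
L(s,\pi,r)=\det\bigl(1-Q^{1/2-s}\,\Theta_r(\pi)\bigr)
\]
for a conjugacy class $\Theta_r(\pi)$ in $\SU(N_r)$, where $N_r=(2g-2)\dim r$. The predicted symmetry group is
\[
K_r=\begin{cases}\SU(N_r)&\text{if $r$ is not self-dual,}\\ \SO(N_r)&\text{if $r$ is symplectic,}\\ \USp(N_r)&\text{if $r$ is orthogonal.}\end{cases}
\]
If $r$ has highest weight $(\lambda_1\geq\dots\geq\lambda_n)$, put $\hgt(r)=\lambda_1-\lambda_n$.

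\begin{thm}[Proposition \ref{prop:average}, Theorem \ref{thm:main}]\label{thm:intro}
Let $r_1,\dots,r_t$ be nontrivial irreducible representations of $\SL_n$, no two of them isomorphic or dual to each other. Put $h=\max\hgt(r_i)$ and $d=\max\dim r_i$, and assume that
\begin{equation}\tag{$*$}\label{eq:star}
g>2hd^2.
\end{equation}
Then all $r_i(\sigma_\pi)$ are geometrically irreducible except for a proportion $O(Q^{-1})$ of the $\pi\in\Pi_m$. As $m\to\infty$, the tuples $(\Theta_{r_i}(\pi))_i$ become equidistributed for the image of the Haar probability measure of $\prod_iK_{r_i}$. For each polynomial test function the error is $O(Q^{-1/2})$.
\end{thm}

For standard $L$-functions the condition is $g>2n^2$. There is no assumption on the characteristic, and the curve need not be generic. The proof has three steps.
\begin{itemize}
\item[Step 1.] Show that a Poincar\'e series has almost all of its mass at a single vector bundle, and almost all of its spectral mass on regular parameters (Section \ref{sec:mass}).
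\item[Step 2.] Replace the Poincar\'e series by an intersection complex, and express Weyl sums as traces of Frobenius (Theorem \ref{thm:intro trace}).
\item[Step 3.] Compute these traces in order at most eight, and deduce the general case (Theorem \ref{thm:vanishing}).
\end{itemize}

Steps 1 and 2 adapt the ``litmus test'' of Chan--Oi \cite[Theorem 3.2]{CO25}, which goes back to Henniart \cite{Hen92}. Chan and Oi compare a geometric and an algebraic construction of representations of a parahoric subgroup. Both give unit vectors, and both are easy to evaluate on very regular elements. For a large residue field these elements carry most of the mass, so the Cauchy--Schwarz inequality makes it unnecessary to understand either construction anywhere else. We use this mechanism, though none of their theorems. Our two unit vectors are the Poincar\'e series and the trace function of the intersection complex $\cF$ of the bundle $\omega^{n-1}\oplus\dots\oplus\omega\oplus\cO_X$. The first has a simple spectral expansion, the second is pure, and we never compute a stalk of $\cF$ on the boundary.

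A product $A$ of Schur polynomials in the $\Theta_{r_i}(\pi)$ is the eigenvalue of a Hecke operator, which comes from a functor $\sA$ on sheaves \cite{Lau87a,FN11}. Let $I(A)$ be the multiplicity space of $\cF$ in the perverse sheaf ${}^pH^0(\sA\cF)$.

\begin{thm}[Theorem \ref{thm:trace}]\label{thm:intro trace}
Assume \eqref{eq:star}. The average of $A$ over the family is $\Tr(\Fr_q^m\mid I(A))+O(Q^{-1/2})$.
\end{thm}

To prove this we must suppress the part of the spectrum where $L$-functions have poles. Detecting poles by averaged Hecke operators is Langlands' idea \cite{Lan04}, and removing unwanted spectrum by multipliers appears in \cite{BLZZ21,CX21}. Our multipliers are only approximate, but they are geometric uniformly in $m$.

In Step 3 we follow Katz's strategy of identifying a group from its low moments \cite{Kat04,Kat12}, here through the theorem of Guralnick--Tiep \cite{GT05}. In Katz's work the group comes from a Tannakian category of sheaves under convolution, and $\Bun_{\PGL_n}$ has no group law. Instead we assemble the spaces $I(A)$ into an associative algebra with an action of a classical group. Pairing with one eigensheaf of Frenkel--Gaitsgory--Vilonen \cite{FGV02} shows that this algebra satisfies a polynomial identity. It is then an Azumaya algebra over a homogeneous space, and the stabilizer of a point takes the place of the monodromy group.

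We close the introduction with two applications. Write $\Av$ for the average over the non-exceptional $\pi$ of Theorem \ref{thm:intro}.

\begin{cor}\label{cor:intro}
Keep the assumptions of Theorem \ref{thm:intro}.
\begin{enumerate}
\item The proportion of $\pi\in\Pi_m$ for which $\prod_iL(s,\pi,r_i)$ has a multiple zero, or vanishes at $s=\frac12$, tends to $0$.
\item For $r=r_i$ and all integers $a,b\geq0$,
\[
\Av\Bigl(L(\tfrac12,\pi,r)^a\,\overline{L(\tfrac12,\pi,r)}^{\,b}\Bigr)=\int_{K_r}\det(1-k)^a\,\overline{\det(1-k)}^{\,b}\,dk+O(Q^{-1/2}).
\]
\end{enumerate}
\end{cor}

\section{Notation and assumptions}

Fix a prime $\ell\nmid q$ and an isomorphism $\Qlb\cong\C$. Weights refer to this isomorphism, and half Tate twists to $q^{1/2}>0$. We write $\Fr_q$ for the geometric Frobenius and $\Fr=\Fr_q^m$. For a sheaf $\cL$ on $X$ we abbreviate $H^i(X_{\overline\F_q},\cL)$ to $H^i(\cL)$.

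Let $F$, $\A$, $\cO$ be the function field, ad\`eles and integral ad\`eles of $X_m=X\otimes\F_Q$. Put $G=\PGL_n$, with diagonal torus $T$ and upper unipotent subgroup $U$, and let $\Bun$ be the stack of $G$-bundles on $X$. The Brauer group of $X_m$ vanishes, so
\[
\Bun(\F_Q)=G(F)\backslash G(\A)/G(\cO)
\]
is the groupoid of rank $n$ vector bundles up to twist. In $L^2(\Bun(\F_Q))$ a point $E$ has mass $|\Aut E|^{-1}$.

Fix a quasi-compact open substack $\Bun^\circ$ containing all bundles whose consecutive Harder--Narasimhan slopes differ by at most $2g-2$. If a gap is larger, the corresponding $\mathrm{Ext}^1$ vanishes, and the value of a function at the bundle is a multiple of a constant term. Hence cusp forms, and likewise the stalks of cuspidal sheaves, vanish outside $\Bun^\circ$.

\subsection{Hecke operators and their spectrum}

The Satake transform $\widehat\phi$ of a spherical Hecke operator $\phi$ is a class function of finitely many variables $g_v\in\SL_n(\C)$, indexed by closed points $v$ of $X_m$. We say that $\phi$ has \emph{height at most $L$} if it is supported on double cosets $(\lambda_v)_v$ with $\sum_v\deg(v)(\lambda_{v,1}-\lambda_{v,n})\leq L$. Height is subadditive under products and preserved by adjoints.

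We use the following consequence of the spectral decomposition \cite{MW95}, the classification of the discrete spectrum \cite{MW89} and the Langlands correspondence with purity \cite[Th\'eor\`emes VI.9, VI.10]{Laf02}. Every point of the joint spectrum $\Sigma_m$ of the Hecke algebra on $L^2(\Bun(\F_Q))$ is evaluation at the Frobenius classes of a lisse Weil sheaf on $X_m$ of the form
\[
\sigma=\bigoplus_j\sigma_j\otimes\Bigl(\Qlb(\tfrac{a_j-1}2)\oplus\Qlb(\tfrac{a_j-3}2)\oplus\dots\oplus\Qlb(\tfrac{1-a_j}2)\Bigr),\qquad\det\sigma=1,
\]
with each $\sigma_j$ irreducible and pure of weight $0$. We write $\phi(\sigma)$ for the value, so that $\|\phi\|=\sup_{\Sigma_m}|\phi(\sigma)|$. We call $\sigma$ \emph{tempered} if all $a_j=1$. The irreducible $\sigma$ are the $\sigma_\pi$ with $\pi\in\Pi_m$, and the eigenspace of $\sigma_\pi$ is spanned by the spherical vector $f_\pi$.

For any representation $r$ of $\SL_n$, with character $\chi_r$, define $p_{r,j}$ for $j\geq1$ by
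\[
\widehat p_{r,j}=-Q^{-j/2}\sum_{\deg v\mid j}\deg(v)\,\chi_r\bigl(g_v^{\,j/\deg v}\bigr).
\]
For a partition $\lambda$, let $A_{r,\lambda}$ be the result of substituting $p_{r,j}$ for the $j$th power sum in the Schur function $s_\lambda$. It has height at most $|\lambda|\hgt(r)$, where $\hgt(r)$ is the largest height of a constituent, and its adjoint is $A_{r^\vee,\lambda}$. By the trace formula,
\begin{equation}\label{eq:p}
p_{r,j}(\sigma)=Q^{-j/2}\sum_{i=0}^2(-1)^{i+1}\Tr\bigl(\Fr^j\mid H^i(r(\sigma))\bigr).
\end{equation}

\subsection{Assumptions on $g$ and $m$}

We fix $r_1,\dots,r_t$ as in Theorem \ref{thm:intro} and assume \eqref{eq:star} throughout. We use it in the form $2g-2\geq4hd^2$, together with $d\geq n\geq2$. We always take $m$ sufficiently large. Implied constants may depend on all the data except $m$ and the point of $\Sigma_m$.

A \emph{letter} is one of the representations $r_i$ or $r_i^\vee$; a self-dual $r_i$ gives a single letter. A \emph{monomial} is a product $A=\prod_kA_{\rho_k,\lambda_k}$ in which the $\rho_k$ are letters, and its \emph{length} is $|A|=\sum|\lambda_k|$. A \emph{word} $w=\rho_1\cdots\rho_k$ is a sequence of letters, and gives the monomial $A_w=\prod_jp_{\rho_j,1}$.

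\section{Regular parameters and the mass of the Poincar\'e series}\label{sec:mass}

\begin{defn}
A point $\sigma\in\Sigma_m$ is \emph{regular} if it is tempered and $r(\sigma)$ is geometrically irreducible for every letter $r$.
\end{defn}

A proper parabolic subgroup of $\SL_n$ acts reducibly on every letter. So a regular $\sigma$ is geometrically irreducible, and we may identify the regular points with a subset $\Pi_m^\reg\subset\Pi_m$. It is stable under duality. We write $\Av$ for the uniform average over it.

Let $\pi\in\Pi_m^\reg$ and let $r$ be a letter. Then $r(\sigma_\pi)$ has only $H^1$, which has dimension $N_r$ and is pure of weight $1$ \cite{Del80}. Let $\Theta_r(\pi)$ be the unitary conjugacy class with the eigenvalues of $Q^{-1/2}\Fr$ on this space. For a lisse sheaf $\cL$ on $X_m$ with trivial determinant, the product formula \cite[Th\'eor\`eme 3.2.1.1]{Lau87b} gives $\det(-\Fr\mid R\Gamma(\cL))^{-1}=Q^{(g-1)\operatorname{rk}\cL}$. As $N_r$ is even, $\det\Theta_r(\pi)=1$. By \eqref{eq:p},
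\[
A_{r,\lambda}(\sigma_\pi)=s_\lambda(\Theta_r(\pi)).
\]
In particular $\Tr\Theta_r(\pi)$ is real if $r$ is self-dual.

\subsection{The Poincar\'e series}

Choose a nonzero rational differential $\alpha$ on $X_m$ and a nontrivial character $\psi_0$ of $\F_Q$. Define a character of $U(F)\backslash U(\A)$ by
\[
\psi(u)=\psi_0\Bigl(\sum_{i,v}\Tr\operatorname{Res}_v(u_{i,i+1}\alpha)\Bigr).
\]
Choose an id\`ele $b$ with $v(b)=-v(\alpha)$ for all $v$. Put $a=\operatorname{diag}(b^{n-1},\dots,b,1)$ and $U_0=aU(\cO)a^{-1}$. For $u\in U(\A)$, the vector bundle $E_u$ given by the lattice $ua\cO^n$ has a full flag with successive quotients $\omega^{n-1},\dots,\omega,\cO_X$. This flag is its Harder--Narasimhan filtration. For $u=1$ we get the split bundle, which we call $E_\omega$.

Give $U(F)\backslash U(\A)$ volume $1$, and let $P_0$ be the finitely supported function with
\[
\langle f,P_0\rangle=\int_{U(F)\backslash U(\A)}f(ua)\overline{\psi(u)}\,du\qquad\text{for all $f$}.
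\]
Put $P=P_0/\|P_0\|$, and let $\mu$ be its spectral measure, a probability measure on $\Sigma_m$. The next lemma is the Kuznetsov formula in a range where no Kloosterman sum occurs.

\begin{lem}\label{lem:kuz}
We have $\|P_0\|^2=\vol(U_0)$. If $\phi$ has height at most $2g-2$, then
\[
\int_{\Sigma_m}\phi\,d\mu=\int_{\prod_v\SU(n)}\widehat\phi\;dg .
\]
\end{lem}

\begin{proof}
We have
\[
\langle\phi P_0,P_0\rangle=\iint_{(U(F)\backslash U(\A))^2}\sum_{\gamma\in G(F)}\phi(a^{-1}u^{-1}\gamma u'a)\,\overline{\psi(u)}\psi(u')\,du\,du'.
\]
Consider a nonzero term, and lift $\gamma$ to $\GL_n(F)$. Let $(\lambda_v)$ be the Cartan invariants of $a^{-1}u^{-1}\gamma u'a$, and put $D=\sum\lambda_{v,n}v$. Then $\gamma$ is a morphism $E_{u'}\to E_u(-D)$. The determinant has degree $0$, so
\[
-n\deg D=\sum_v\deg(v)\sum_i(\lambda_{v,i}-\lambda_{v,n})\leq(n-1)(2g-2).
\]
Thus $-\deg D<2g-2$. By comparing slopes, $\gamma$ preserves the flags, that is, $\gamma\in T(F)U(F)$.

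Unfold the sum over $U(F)$, so that $u'$ runs over $U(\A)$. In the term of $\tau\in T(F)$, replace $u'$ by $\tau^{-1}u\tau u'$. The integral over $u$ is then that of $\psi(\tau^{-1}u\tau)\overline{\psi(u)}$, which vanishes unless $\tau=1$, since $G$ is adjoint. Hence
\[
\langle\phi P_0,P_0\rangle=\int_{U(\A)}\phi(a^{-1}ua)\psi(u)\,du .
\]
The character $u\mapsto\psi(aua^{-1})$ has conductor zero at each place. For such a local character $\psi_v$, with $\vol U(\cO_v)=1$, the Casselman--Shalika formula says that $\int_{U(F_v)}\phi_v\psi_v$ is the coefficient of the trivial character in $\widehat\phi_v$ \cite[\S5]{FGKV98}. So the last display equals $\vol(U_0)\int\widehat\phi\,dg$.
\end{proof}

Let $\delta$ be the positive unit vector supported at $E_\omega$.

\begin{lem}\label{lem:delta}
We have $\|P-\delta\|=O(Q^{-1/2})$.
\end{lem}

\begin{proof}
Since $H^1(X_m,\omega^k)=0$ for $k\geq2$, the superdiagonal entries identify $U(F)\backslash U(\A)/U_0$ with $H^1(X_m,\omega)^{n-1}$. Each class has volume $Q^{1-n}$. Only the zero class gives $E_\omega$, as one sees from the rank two subquotients of the filtration. Put $c=|U(F)\cap U_0|$. Then $\vol(U_0)=cQ^{1-n}$ and $|\Aut E_\omega|=c(Q-1)^{n-1}$. Therefore
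\[
\langle\delta,P\rangle=|\Aut E_\omega|^{1/2}\,Q^{1-n}\vol(U_0)^{-1/2}=(1-Q^{-1})^{(n-1)/2}.\qedhere
\]
\end{proof}

\subsection{A test for regularity}

Write $A_{r,k}$ for $A_{r,(k)}$.

\begin{lem}\label{lem:test}
Let $r$ be any representation, let $\sigma$ be tempered, and put $c=\dim H^2(r(\sigma))$.
\begin{enumerate}
\item We have $A_{r,\lambda}(\sigma)=O(Q^{|\lambda|/2})$, and $A_{r,\lambda}(\sigma)=O(1)$ if $c=0$.
\item If $c>0$, then $Q^{-c/2}|A_{r,c}(\sigma)|=1+O(Q^{-1/2})$.
\end{enumerate}
\end{lem}

\begin{proof}
The space $H^i(r(\sigma))$ has bounded dimension and is pure of weight $i$. Also $\dim H^0=c$, by geometric semisimplicity. So (1) follows from \eqref{eq:p}. The same formula gives
\[
\sum_{k\geq0}Q^{-k/2}A_{r,k}(\sigma)z^k=\prod_{i=0}^2\det\bigl(1-zQ^{-1}\Fr\mid H^i(r(\sigma))\bigr)^{(-1)^i}.
\]
The factors with $i=0,1$ are $1+O(Q^{-1/2})$ coefficientwise. The factor with $i=2$ is a polynomial of degree $c$ whose leading coefficient has absolute value $1$.
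\end{proof}

To detect temperedness, let $C_0$ be the Hecke operator with
\[
\widehat C_0=Q^{-1}\sum_{\deg v=1}\det\bigl(1-Q^{-1}g_v\mid\mathfrak{gl}_n\bigr).
\]
With $\kappa=Q^{-1}|X(\F_Q)|=1+O(Q^{-1/2})$, we have
\begin{equation}\label{eq:C0}
C_0=\kappa-\sum_{j\geq1}(-Q)^{-j}Q^{-1/2}\,p_{\wedge^j\mathfrak{gl}_n,1}.
\end{equation}
If $\sigma$ is tempered, then $C_0(\sigma)=\kappa+O(Q^{-1})$. If not, then at each rational point two Frobenius eigenvalues have ratio $Q$, and $C_0(\sigma)=0$.

\begin{prop}\label{prop:mass}
The non-regular points have $\mu$-measure $O(Q^{-1})$.
\end{prop}

\begin{proof}
The operator $C_0$ has height at most $2n-2$. Lemma \ref{lem:kuz} gives $\int C_0\,d\mu=\kappa+O(Q^{-1})$, so the non-tempered points have measure $O(Q^{-1})$.

Suppose that $\sigma$ is tempered and that $r(\sigma)$ is geometrically reducible for a letter $r$. Let $r'$ be the trace zero part of $\End(r)$. Then $c=\dim H^2(r'(\sigma))$ satisfies $1\leq c<d^2$, and $|A_{r',c}(\sigma)|^2\geq Q/2$ by Lemma \ref{lem:test}. By Chebyshev's inequality it is enough to prove $\int|A_{r',k}|^2d\mu=O(1)$ for $k<d^2$.

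The operator $A_{r',k}A_{r',k}^*$ has height at most $4hk\leq2g-2$. By Lemma \ref{lem:kuz} we may therefore treat the $g_v$ as independent Haar-random elements of $\SU(n)$. In $\widehat p_{r',j}$, the points of degree less than $j$ contribute $O(1)$. The points of degree $j$ contribute $Q^{-j/2}$ times a sum of $O(Q^j)$ independent bounded variables. These have mean zero, because $r'$ has no invariants. So each moment of each $\widehat p_{r',j}$ is bounded, and $A_{r',k}$ is a fixed polynomial in them.
\end{proof}

\subsection{Averages over the family}

For a letter $r$ and a monomial $A$, put
\[
C_r=\prod_{k=1}^{d}\bigl(1-Q^{-k}A_{r,k}A_{r^\vee,k}\bigr),\qquad B_A=C_0\prod_{i=1}^tC_{r_i}^{\,|A|}.
\]

\begin{prop}\label{prop:average}
We have $|\Pi_m^\reg|=|\Pi_m|\,(1+O(Q^{-1}))$. For every monomial $A$, the operators $B_A$ and $B_AA$ have norm $O(1)$, and
\[
\|B_AP-P\|=O(Q^{-1/2}),\qquad\Av(A)=\langle B_AAP,P\rangle+O(Q^{-1/2}).
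\]
\end{prop}

\begin{proof}
The operator $B_A$ vanishes at non-tempered points. At a tempered point, Lemma \ref{lem:test} shows that $C_r$ is $1+O(Q^{-1})$ if $H^2(r(\sigma))=0$, and $O(Q^{-1/2})$ otherwise. If all $H^2(r_i(\sigma))$ vanish, then $A(\sigma)=O(1)$. If not, then $A(\sigma)=O(Q^{|A|/2})$ and $B_A(\sigma)=O(Q^{-|A|/2})$. This proves the norm bounds.

At regular points $B_A=1+O(Q^{-1/2})$. Proposition \ref{prop:mass} now gives the estimate for $B_AP-P$, and also
\[
\langle B_AAP,P\rangle=\sum_{\pi\in\Pi_m^\reg}\mu(\{\sigma_\pi\})A(\sigma_\pi)+O(Q^{-1/2}).
\]

By the Rankin--Selberg method \cite[\S4]{JS81}, $\|f_\pi\|^2$ is a constant times $|\langle f_\pi,P_0\rangle|^2\operatorname{Res}_{s=1}L(s,\pi\times\pi^\vee)$, the constant depending only on $X_m$ and $n$. Thus
\[
\mu(\{\sigma_\pi\})=c_m/L(1,\pi,\mathfrak{sl}_n)
\]
with $c_m$ independent of $\pi$. Geometrically, $\sigma_\pi$ is a sum of $e$ distinct irreducible sheaves which Frobenius permutes cyclically. The eigenvalues of $Q^{-1}\Fr$ on $H^2(\mathfrak{sl}_n(\sigma_\pi))$ are the nontrivial $e$th roots of unity. Hence $\mu(\{\sigma_\pi\})=e\,c_m(1+O(Q^{-1/2}))$, with $e=1$ for regular $\pi$. Proposition \ref{prop:mass} gives
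\[
c_m|\Pi_m^\reg|=1+O(Q^{-1/2}),\qquad c_m|\Pi_m\smallsetminus\Pi_m^\reg|=O(Q^{-1}),
\]
and the remaining assertions follow.
\end{proof}

For a word $w$, let $M(w)$ be the number of perfect matchings of its positions in which each letter is matched with its dual.

\begin{cor}\label{cor:wick}
If $w$ has length at most $8$, then $\Av(A_w)=M(w)+O(Q^{-1/2})$.
\end{cor}

\begin{proof}
Let $w'$ be a word of length at most $16$. Since $16h\leq2g-2$, Lemma \ref{lem:kuz} applies to $A_{w'}$. Expand the product of the sums $-Q^{-1/2}\sum_{\deg v=1}\chi_r(g_v)$. A term in which some $v$ occurs exactly once has mean zero. The terms in which each $v$ that occurs does so at least twice, and one of them at least three times, contribute $O(Q^{-1/2})$. Orthogonality of characters then gives $\langle A_{w'}P,P\rangle=M(w')+O(Q^{-1/2})$.

In particular $\|A_wP\|=O(1)$. By Cauchy--Schwarz and normality of $B=B_{A_w}$,
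\[
|\langle BA_wP,P\rangle-\langle A_wP,P\rangle|\leq\|A_wP\|\cdot\|BP-P\|=O(Q^{-1/2}).
\]
Now apply Proposition \ref{prop:average}.
\end{proof}

\section{Hecke functors and their trace functions}

Complexes on $\Bun$ are bounded and constructible on each quasi-compact open substack. Morphisms are taken over $\overline\F_q$. For a complex $K$ defined over $\F_q$ and $E\in\Bun(\F_Q)$, put
\[
t_K(E)=(-1)^{(n-1)\deg E}\sum_i(-1)^i\Tr(\Fr\mid H^i(K)_E).
\]
The first sign is constant on each component of $\Bun$. It absorbs the parity of the Satake sheaves.

\subsection{Averaged Hecke functors}

Let $\sH_r\colon D(\Bun)\to D(X\times\Bun)$ be the Hecke functor of a representation $r$. We normalize its Satake sheaf to be perverse and pure of weight $0$ on the affine Grassmannian. The functor is a $!$-integral transform with a kernel $\cK_r$ on $X\times\Bun\times\Bun$. The composite of $\sH_r$ and $\sH_{r'}$ has a kernel $\cK_{r,r'}$ on $X^2\times\Bun\times\Bun$. Geometric Satake gives the following (\cite{MV07}, \cite[Th\'eor\`eme 1.17]{Laf18}).
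\begin{itemize}
\item[(H1)] The kernel $\cK_r$ is an additive functor of $r$. The trivial representation gives $K\mapsto\Qlb\boxtimes K$. Exchanging the two copies of $\Bun$ exchanges $\cK_r$ and $\cK_{r^\vee}$.
\item[(H2)] The restriction of $\cK_{r,r'}$ to the diagonal of $X^2$ is $\cK_{r\otimes r'}$.
\item[(H3)] There is a fusion isomorphism from $\cK_{r,r'}$ to the pullback of $\cK_{r',r}$ under the exchange of the two copies of $X$. On the diagonal it is induced by the flip $r\otimes r'\to r'\otimes r$. These isomorphisms satisfy the relations of the symmetric groups.
\end{itemize}
Put
\[
\sV_r=R\Gamma(X,\sH_r(-))[1](\tfrac12).
\]
By (H3), with the Koszul rule for the shifts, $S_k$ acts on $\sV_r^k$. Let $\sV_{r,\lambda}$ be the direct summand cut out by a Young idempotent of shape $\lambda$. To a monomial $A=\prod A_{\rho_k,\lambda_k}$ we attach the composite $\sA$ of the functors $\sV_{\rho_k,\lambda_k}$. For a word $w$ we write $\sV_w$ for this composite. The next lemma is standard; compare \cite{Lau87a,FN11}.

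\begin{lem}\label{lem:dictionary}
The functor $\sV_{r,\lambda}$ preserves purity of weight $0$, and $t_{\sV_{r,\lambda}K}=A_{r,\lambda}\,t_K$ for every $m$.
\end{lem}

\begin{proof}
Locally in the smooth topology, the complex on the Hecke stack is an external product of $K$, a Satake sheaf and a constant sheaf. We push it forward along a representable proper map, so purity is preserved.

By the formula for $s_\lambda$ in terms of power sums, it remains to show that $\tau\circ\Fr$ on $\sV_r^kK$ has trace function $\prod_jp_{r,k_j}\,t_K$ when $\tau\in S_k$ has cycle lengths $k_j$. Apply the trace formula on $X^k$ to $\tau\circ\Fr$. A $j$-cycle contributes a sum over $X(\F_{Q^j})$, and a factor $-Q^{-j/2}$ from the shift, the twist and the Koszul rule. At a point over $v$, the kernel is the Weil restriction of the Satake sheaf of $r^{\otimes j/\deg v}$, with Frobenius twisted by the cyclic permutation. Its Satake transform is the trace of that permutation composed with $g_v$, namely $\chi_r(g_v^{\,j/\deg v})$.
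\end{proof}

\subsection{Comparison with an intersection complex}

The bundle $E_\omega$ defines a locally closed substack of the neutral component of $\Bun$. Let $\cF$ be the intersection complex of its closure, normalized to be perverse and pure of weight $0$.

Let $K$ be pure of weight $0$ and of bounded perverse amplitude. Put
\[
I^i(K)=\Hom(\cF,{}^pH^iK),\qquad c_K(m)=\sum_i(-1)^i\Tr(\Fr\mid I^i(K)).
\]
On each quasi-compact open substack, $K$ is geometrically a finite sum of shifts of simple perverse sheaves \cite{BBD82,Sun12b}. So $I^i(K)$ is finite-dimensional and pure of weight $i$.

The splitting also holds on all of $\Bun$. Indeed, Hom spaces on quasi-compact opens are finite-dimensional, so Hom on $\Bun$ is their inverse limit. The splittings over the members of an exhaustion form an inverse system of nonempty finite-dimensional affine spaces, and such a system has nonempty limit. Thus
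\begin{equation}\label{eq:split}
K\cong K'\oplus\bigoplus_iI^i(K)\otimes\cF[-i],
\end{equation}
where $\cF$ is not a perverse constituent of $K'$.

\begin{prop}\label{prop:compare}
Let $\Bun'\supset\Bun^\circ$ be a quasi-compact open substack. Take norms and inner products on $\Bun'(\F_Q)$.
\begin{enumerate}
\item We have $\|t_\cF-\epsilon P\|=O(Q^{-1/2})$ for a sign $\epsilon$ independent of $\Bun'$.
\item Let $K_1,\dots,K_s$ be fixed pure complexes as above, and let $f=\sum a_j(m)t_{K_j}$ with arbitrary complex coefficients. If $\|f\|=O(1)$, then
\[
\langle f,t_\cF\rangle=\sum_ja_j(m)c_{K_j}(m)+O(Q^{-1/2}).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Using a level structure, write $\Bun'$ as the quotient of a scheme $Y$ of finite type by a connected linear algebraic group. Pull back perverse sheaves to $Y$, with the shift and twist that preserve perversity and weight. Geometric simplicity is preserved, and inner products are multiplied by $1+O(Q^{-1})$.

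Let $S$ be a geometrically simple perverse sheaf of weight $0$ on $Y$. On a stratum $Z$ outside the open stratum of its support, its stalks lie in degrees less than $-\dim Z$. So $t_S=O(Q^{(-\dim Z-1)/2})$ there, and the total mass of $t_S$ off the open stratum is $O(Q^{-1})$.

The open stratum of $\cF$ is $E_\omega$. Its automorphism group is connected, of dimension $e$ say, and $t_\cF(E_\omega)=(-1)^eQ^{e/2}$. Hence $\|t_\cF-(-1)^e\delta\|=O(Q^{-1/2})$, and (1) follows from Lemma \ref{lem:delta}.

The $K_j$ have finitely many geometric simple constituents $S$ on $\Bun'$, and we include $\cF$ among them. Give each a Weil structure of weight $0$ over its field of definition. Then $f=\sum b_St_S$, where the sum is over those $S$ which are stable under $\Fr$, and $b_\cF=\sum a_j(m)c_{K_j}(m)$. The mass estimate above, with Deligne's theorem on the open strata, shows that the Gram matrix of the $t_S$ is the identity plus $O(Q^{-1/2})$; compare \cite[\S1.7]{Kat05}. So $\|f\|=O(1)$ forces $b_S=O(1)$ for all $S$, and (2) follows.
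\end{proof}

\subsection{A Hecke eigensheaf}

We recall the existence theorem for $\GL_n$. The assertion on trace functions rests on \cite{FGKV98}.

\begin{thm}[\cite{FGV02,Gai04}]\label{thm:FGV}
Let $\sigma$ be a geometrically irreducible lisse sheaf of rank $n$ on $X_m$. There is a cuspidal perverse Weil sheaf $\Aut_\sigma$ on $\Bun_{\GL_n}$, geometrically simple on each component, with $\sH_{\wedge^i}\Aut_\sigma\cong\wedge^i\sigma\boxtimes\Aut_\sigma$ for $1\leq i\leq n$. On each component, its trace function is a nonzero multiple of the spherical cusp form attached to $\sigma$.
\end{thm}

\begin{lem}\label{lem:descent}
If $\det\sigma=1$, then $\Aut_\sigma$ is, up to shift, the pullback of a perverse sheaf $\cA$ on $\Bun$. This sheaf is simple on each component and vanishes outside $\Bun^\circ$. Geometrically, $\sH_r\cA\cong r(\sigma)\boxtimes\cA$ for every representation $r$ of $\SL_n$.
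\end{lem}

\begin{proof}
Pullback along a smooth surjection with connected fibres is fully faithful on perverse sheaves, after a shift, and preserves simplicity \cite[\S4.2]{BBD82}. A perverse sheaf descends along such a map if its two pullbacks to the fibre product are isomorphic.

Let $\nu\colon X^k\to X^{(k)}$ be the symmetrization map, and let $\beta\colon X^{(k)}\times\Bun_{\GL_n}\to\Bun_{\GL_n}$ send $(D,E)$ to $E(D)$. On each component, $\beta^*\Aut_\sigma$ is a shifted simple perverse sheaf. By the $n$th Hecke property its pullback under $\nu$ is $\Qlb\boxtimes\Aut_\sigma$. Hence it is a summand of $\nu_*\Qlb\boxtimes\Aut_\sigma$, of the form $\cL\boxtimes\Aut_\sigma$ with $\nu^*\cL$ constant of rank one. The only simple summand of $\nu_*\Qlb$ with nonzero stalks on the small diagonal is $\Qlb$. So $\cL=\Qlb$.

For $k\geq2g-1$, the map from $X^{(k)}$ to the Picard stack $\Pic^k$ is smooth and surjective with connected fibres. It follows that $\Aut_\sigma$ is invariant under the action of $\Pic^0$, and under twisting by a point of $X$. Each component of $\Bun_{\GL_n}$ is a $\Pic^0$-torsor over a component of $\Bun$. So $\Aut_\sigma$ descends, and the support assertion follows from cuspidality.

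Finally, extend $r$ to a polynomial representation of $\GL_n$. There are sums $\rho,\rho'$ of tensor products of the $\wedge^i$ with $r\oplus\rho\cong\rho'$. By (H2), the eigenproperty holds for $\rho$ and $\rho'$. It follows for $r$ by cancellation of semisimple perverse sheaves, and it descends by full faithfulness.
\end{proof}

For such an $\cA$, put
\[
\Phi^i(K)=H_c^i(\Bun_{\overline\F_q},K\otimes\cA).
\]
This is cohomology of a stack of finite type, so it is finite-dimensional and vanishes for large $i$. Put $\cE_r=r(\sigma)^\vee$. By (H1), the transpose of $\sH_r$ takes $\cA$ to $\cE_r\boxtimes\cA$. Base change and the projection formula then give isomorphisms, natural in $K$,
\begin{equation}\label{eq:module}
\Phi^i(\sV_rK)\cong\bigoplus_{j=-1}^{1}H^{1+j}(\cE_r)\otimes\Phi^{i-j}(K).
\end{equation}

\begin{lem}\label{lem:nonzero}
For some $m$ and some regular $\sigma\in\Sigma_m$, not all $\Phi^i(\cF)$ vanish.
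\end{lem}

\begin{proof}
By Propositions \ref{prop:mass} and \ref{prop:compare}(1), for large $m$ the restriction of $t_\cF$ to $\Bun^\circ$ has nonzero projection to the span of the regular $f_\pi$. This span is stable under complex conjugation. So $\sum_Et_\cF(E)f_\pi(E)/|\Aut E|\neq0$ for some regular $\pi$. By the trace formula for stacks \cite{Sun12a}, this sum is a nonzero multiple of the trace of $\Fr$ on $\Phi^*(\cF)$ for $\sigma=\sigma_\pi$.
\end{proof}

We fix such a $\sigma$ and its eigensheaf for the rest of the paper, and regard them as objects over $\overline\F_q$. The integer $m$ is again variable. Let $i_0$ be the largest degree with $\Phi^{i_0}(\cF)\neq0$, and put $\Phi=\Phi^{i_0}$ and $W=\Phi(\cF)$. For a letter $r$, the sheaf $\cE_r$ is irreducible, and only $H_r=H^1(\cE_r)$ contributes to \eqref{eq:module}. So for a word $w=\rho_1\cdots\rho_k$,
\begin{equation}\label{eq:word}
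\Phi(\sV_w\cF)\cong H_w\otimes W,\qquad H_w=H_{\rho_1}\otimes\dots\otimes H_{\rho_k}.
\end{equation}

\section{Geometric realization of Weyl sums}

For a monomial $A$, put $I(A)=I^0(\sA\cF)$.

\begin{thm}\label{thm:trace}
For every monomial $A$,
\[
\Av(A)=\Tr(\Fr_q^m\mid I(A))+O(Q^{-1/2}).
\]
\end{thm}

\begin{proof}
We first bound the degrees in which $\cF$ occurs. If $I^i(K)\neq0$, then $\Phi^{i_0+i}(K)\neq0$ by \eqref{eq:split}. Let $A'$ be a monomial and $r$ an arbitrary representation. By \eqref{eq:module}, the spaces $I^i(\sA'\cF)$ vanish for $i>0$, and the spaces $I^i(\sV_r\sA'\cF)$ vanish for $i>1$. Since $I^i$ has weight $i$, we obtain
\begin{equation}\label{eq:c}
c_{\sA'\cF}(m)=\Tr(\Fr_q^m\mid I(A'))+O(Q^{-1/2})=O(1),\qquad c_{\sV_r\sA'\cF}(m)=O(Q^{1/2}).
\end{equation}

Expand $B_AA$ using \eqref{eq:C0} and the definition of $C_r$. It is $\kappa A$, plus monomials $A'$ with coefficients $O(Q^{-1})$, plus operators $p_{r,1}A'$ with coefficients $O(Q^{-3/2})$. The finite list of terms does not depend on $m$. By Lemma \ref{lem:dictionary}, the function $f=B_AA\,t_\cF$ is the corresponding combination of trace functions of pure complexes.

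The height of $B_AA$ is bounded independently of $m$. So there is a quasi-compact open $\Bun'\supset\Bun^\circ$, independent of $m$, such that $f$ agrees on $\Bun^\circ$ with $B_AA\,t'$, where $t'$ is $t_\cF$ cut off to $\Bun'$. Both $\|t'\|$ and $\|B_AA\|$ are $O(1)$. Hence $f$ has bounded norm on $\Bun^\circ$, and Proposition \ref{prop:compare}(2) together with \eqref{eq:c} gives
\[
\langle f,t_\cF\rangle_{\Bun^\circ}=\Tr(\Fr_q^m\mid I(A))+O(Q^{-1/2}).
\]
On the other hand, by Proposition \ref{prop:compare}(1) and Cauchy--Schwarz, the left side is $\langle B_AAP,P\rangle+O(Q^{-1/2})$. We conclude by Proposition \ref{prop:average}.
\end{proof}

\begin{cor}\label{cor:low}
If $w$ has length at most $8$, then $\dim I(A_w)=M(w)$.
\end{cor}

\begin{proof}
By Corollary \ref{cor:wick}, $\Tr(\Fr_q^m\mid I(A_w))$ tends to $M(w)$. The eigenvalues have absolute value $1$, so their $m$th powers all tend to $1$ along some sequence $m\to\infty$.
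\end{proof}

\section{From eighth moments to all moments}

Poincar\'e duality identifies $H_{r^\vee}$ with $H_r^*$. If $r$ is self-dual, it gives a form on $H_r$, which is symmetric if $r$ is symplectic and alternating if $r$ is orthogonal. Accordingly, let $\Gamma_i$ be $\GL(H_{r_i})$, $\mathrm{O}(H_{r_i})$ or $\Sp(H_{r_i})$. Put $\Gamma=\prod_i\Gamma_i$. Its derived group $\Gamma'$ is the complexification of $\prod_iK_{r_i}$.

For a monomial $A=\prod_kA_{\rho_k,\lambda_k}$, let $H_A=\bigotimes_kS_{\lambda_k}(H_{\rho_k})$ be the corresponding product of Schur modules. The aim of this section is the following result.

\begin{thm}\label{thm:vanishing}
If $H_A$ has no nonzero $\Gamma'$-invariant vector, then $I(A)=0$.
\end{thm}

\subsection{Morphisms between words}

Using \eqref{eq:word}, let
\[
\cC(w,w')\subset\Hom(H_w\otimes W,H_{w'}\otimes W)
\]
be the image under $\Phi$ of $\Hom(\sV_w\cF,\sV_{w'}\cF)$. We write $\varnothing$ for the empty word.

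\begin{lem}\label{lem:C}
\begin{enumerate}
\item The spaces $\cC(w,w')$ are closed under composition, and $\id_{H_r}\otimes\,\cC(w,w')\subset\cC(rw,rw')$ for every letter $r$.
\item We have $\cC(\varnothing,\varnothing)=\C\cdot\id_W$.
\item We have $\Hom_\Gamma(H_w,H_{w'})\otimes\id_W\subset\cC(w,w')$.
\item Let $\sA$ be cut out of $\sV_w$ by a product $e$ of Young idempotents. Then $\dim I(A)$ is the rank of the pairing
\[
\cC(w,\varnothing)\times\cC(\varnothing,w)\to\C,\qquad(f',f)\mapsto f'\circ(e\otimes\id_W)\circ f,
\]
where $e$ acts on $H_w$ by permutations of the factors.
\end{enumerate}
\end{lem}

\begin{proof}
Part (1) is the naturality of \eqref{eq:module}. Part (2) holds because $\cF$ is simple.

For (3), the first fundamental theorem of invariant theory \cite[Chapter 5]{GW09} says that $\Gamma$-maps between the $H_w$ are spanned by composites of flips, contractions and coevaluations of adjacent factors. Each $\sV_{w''}\cF$ is supported on one component of $\Bun$. By (1), it is therefore enough to give natural transformations
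\[
\sV_r\sV_{r'}\to\sV_{r'}\sV_r,\qquad\sV_r\sV_{r^\vee}\to\id,\qquad\id\to\sV_r\sV_{r^\vee}
\]
which induce nonzero multiples of these three maps on $\Phi(K)$, for $K$ supported on one component. We define them by morphisms of kernels. Such a morphism acts on $\Phi$ through the map it induces on the transforms of $\cA$ by the transposed kernels. Recall that $\cA$ is simple on each component.

The first transformation comes from (H3). It induces an isomorphism of $\cE_r\boxtimes\cE_{r'}\boxtimes\cA$ with the exchanged copy of $\cE_{r'}\boxtimes\cE_r\boxtimes\cA$. By Schur's lemma this is a nonzero multiple of the tautological isomorphism, so it gives a nonzero multiple of the flip of $H_r\otimes H_{r'}$.

For the second, restrict $\cK_{r,r^\vee}$ to the diagonal, apply the split surjection $r\otimes r^\vee\to\C$, and use the trace map $R\Gamma(X,\Qlb)[2]\to\Qlb$. The induced map $\cE_r\otimes\cE_r^\vee\to\Qlb$ is nonzero, so it is a multiple of evaluation. We obtain a nonzero multiple of the Poincar\'e pairing.

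For the third, use the unit $\Qlb\to R\Gamma(X,\Qlb)$, the split injection $\C\to r\otimes r^\vee$, and the Gysin map of the diagonal of $X^2$. We obtain a nonzero multiple of the class of the diagonal in $H^2(X^2,\cE_r\boxtimes\cE_r^\vee)=H_r\otimes H_r^*$. This class is the coevaluation, up to sign. This proves (3).

When $r=r'$, the multiple of the flip is $\pm1$, since fusion is an involution. By (H3), its invariants on the diagonal are $\Sym^2(\cE_r)\boxtimes\cA$, so comparing ranks shows that the sign is $+1$. Thus $e$ acts on $\Phi(\sV_w\cF)$ as stated in (4). By \eqref{eq:split}, $\dim I(A)$ is the rank of the composition pairing between $\Hom(\sA\cF,\cF)$ and $\Hom(\cF,\sA\cF)$. As $W\neq0$, the functor $\Phi$ is injective on $\End(\cF)$, and (4) follows.
\end{proof}

\subsection{An Azumaya algebra}

View $f\in\cC(\varnothing,w)$ as an element of $H_w\otimes\End(W)$. For $\xi\in H_w^*$, let $f_\xi$ be the function $\gamma\mapsto(\gamma\xi\otimes\id)(f)$ from $\Gamma$ to $\End(W)$. Let
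\[
R\subset\C[\Gamma]\otimes\End(W)
\]
be the span of all the $f_\xi$. It is stable under right translation by $\Gamma$. It is a unital subalgebra, because $f_\xi f'_{\xi'}$ is the coefficient at $\xi'\otimes\xi$ of $(\id\otimes f)\circ f'$.

The map $f\mapsto(\xi\mapsto f_\xi)$ is an isomorphism
\begin{equation}\label{eq:R}
\cC(\varnothing,w)\cong\Hom_\Gamma(H_w^*,R).
\end{equation}
Injectivity follows by evaluating at $\gamma=1$. For surjectivity, note that an equivariant map $H_w^*\to R$ lands in the sum of the images of finitely many $f_j\in\cC(\varnothing,w_j)$. By complete reducibility it lifts to $\bigoplus H_{w_j}^*$. So it comes from $\sum(u_j\otimes\id)\circ f_j$ with $u_j\in\Hom_\Gamma(H_{w_j},H_w)$, and this lies in $\cC(\varnothing,w)$ by Lemma \ref{lem:C}(3).

In particular $R^\Gamma=\C$. Contractions and coevaluations identify $\cC(w,\varnothing)$ with $\cC(\varnothing,w^\vee)=\Hom_\Gamma(H_w,R)$, where $w^\vee$ is the dual word. The composition pairing becomes
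\begin{equation}\label{eq:pairing}
(f',f)\longmapsto\sum_jf'(x_j)f(x_j^*)\in R^\Gamma,
\end{equation}
for dual bases $(x_j)$ and $(x_j^*)$.

A proper $\Gamma$-stable two-sided ideal of $R$ has no nonzero invariants, and so neither does the sum $J$ of all such ideals. Put $\overline R=R/J$. This algebra is \emph{$\Gamma$-simple}: its only $\Gamma$-stable ideals are $0$ and $\overline R$. It satisfies $\overline R{}^\Gamma=\C$, and the pairing \eqref{eq:pairing} depends only on the images of $f$ and $f'$ in $\overline R$.

\begin{prop}\label{prop:azumaya}
The algebra $\overline R$ is Azumaya over its centre $Z$, and $Z\cong\C[\Gamma/\Lambda]$ for a reductive subgroup $\Lambda\subset\Gamma$. For every word $w$,
\[
\dim I(A_w)=\dim\Hom_\Gamma(H_w^*,\overline R).
\]
\end{prop}

\begin{proof}
The algebra $\overline R$ satisfies the polynomial identities of $\End(W)$. Its Jacobson radical is $\Gamma$-stable, hence zero. By Kaplansky's theorem its primitive quotients are central simple of bounded degree. Let $s$ be the largest degree. Then $\overline R$ satisfies the identities of $s\times s$ matrices.

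If $s>1$, the values of the identities of $(s-1)\times(s-1)$ matrices generate a nonzero $\Gamma$-stable ideal, which must be $\overline R$. So no nonzero quotient satisfies those identities. The Artin--Procesi theorem \cite{Art69,Pro72} says that under these two conditions $\overline R$ is Azumaya of rank $s^2$. The case $s=1$ is clear. The ideals of $\overline R$ then correspond to those of $Z$, so $Z$ is $\Gamma$-simple.

Since $Z$ has countable dimension over $\C$, it has a $\C$-point $z$. Let $\Lambda$ be its stabilizer. By $\Gamma$-simplicity, the orbit map embeds $Z$ in $\C[\Gamma/\Lambda]$. Choose a finitely generated $\Gamma$-stable subalgebra $Z_0$ on whose spectrum the image of $z$ still has stabilizer $\Lambda$. Then $\Spec Z_0$ is the closure of an orbit $\Gamma/\Lambda$.

The ideal of the boundary of this orbit is nonzero and $\Gamma$-stable. It therefore generates the unit ideal of $Z$, and hence of some finitely generated $\Gamma$-stable subalgebra $Z_1\supset Z_0$. Now $\Spec Z_1$ is also the closure of an orbit $\Gamma/\Lambda$, and it maps equivariantly to $\Gamma/\Lambda$. So it has no orbit of smaller dimension, and it equals $\Gamma/\Lambda$. Thus $Z=Z_1=\C[\Gamma/\Lambda]$, and $\Lambda$ is reductive by Matsushima's criterion.

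Let $\tau\colon\overline R\to\C$ be the unique invariant functional with $\tau(1)=1$. By uniqueness it factors through the reduced trace, so $\tau(xy)=\tau(yx)$. The radical of the form $\tau(xy)$ is then a proper $\Gamma$-stable two-sided ideal, hence zero. It follows that \eqref{eq:pairing} is nondegenerate on $\Hom_\Gamma(H_w,\overline R)\times\Hom_\Gamma(H_w^*,\overline R)$. Lemma \ref{lem:C}(4) gives the last assertion.
\end{proof}

\subsection{Identification of the group}

We use the following case of Larsen's eighth moment conjecture.

\begin{thm}[{\cite[Theorem 1.4]{GT05}}]\label{thm:GT}
Let $H$ be a complex vector space of dimension at least $7$, and let $\mathcal G$ be $\GL(H)$, $\mathrm O(H)$ or $\Sp(H)$. Let $\Lambda\subset\mathcal G$ be a closed subgroup with reductive identity component. If $\End_\Lambda(H^{\otimes4})=\End_{\mathcal G}(H^{\otimes4})$, then $\Lambda$ contains $[\mathcal G,\mathcal G]$.
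\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Let $w$ have length at most $8$. Each $N_{r_i}$ is at least $32$, so the invariants attached to matchings form a basis of $H_w^\Gamma$. Thus $\dim H_w^\Gamma=M(w)$. By Corollary \ref{cor:low} and Proposition \ref{prop:azumaya},
\begin{equation}\label{eq:gap}
\Hom_\Gamma(H_w^*,\overline R/\C)=0.
\end{equation}
Since $\Hom_\Gamma(H_w^*,Z)=H_w^\Lambda$, we deduce that $H_w^\Lambda=H_w^\Gamma$. By Theorem \ref{thm:GT}, the projection of $\Lambda$ to each $\Gamma_i$ contains the derived group of $\Gamma_i$.

Let $\mathfrak g_i$ be the simple Lie algebra of that derived group. It is the isomorphic image of a unique simple ideal $\mathfrak s_i$ of $\Lie\Lambda$. Suppose that $\mathfrak s_i=\mathfrak s_j$ with $i\neq j$. Then $\mathfrak g_i\cong\mathfrak g_j$ as $\Lambda$-modules. This gives a $\Lambda$-invariant vector in $H_{r_i}\otimes H_{r_i}^*\otimes H_{r_j}\otimes H_{r_j}^*$ which is not $\Gamma$-invariant, a contradiction. So the $\mathfrak s_i$ are distinct, and $\Lambda\supset\Gamma'$.

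As $\Gamma'$ is normal, it acts trivially on $Z$. Hence $\Lie\Gamma'$ acts on $\overline R$ by $Z$-linear derivations. These are inner, because $\overline R$ is Azumaya, so the action is given by a $\Gamma$-equivariant map $\Lie\Gamma'\to\overline R/Z$. But $\Lie\Gamma'$ is a direct summand of $\bigoplus_iH_{r_i}\otimes H_{r_i}^*$. By \eqref{eq:gap} the map is zero. Thus the connected group $\Gamma'$ acts trivially on $\overline R$.

Finally, let $A$, $w$ and $e$ be as in Lemma \ref{lem:C}(4), so that $eH_w\cong H_A$. For $f\in\cC(\varnothing,w)$, the map $H_w^*\to\overline R$ attached to $(e\otimes\id)\circ f$ factors through $H_A^*$. If $H_A$ has no $\Gamma'$-invariants, this map is zero. The pairing in Lemma \ref{lem:C}(4) then vanishes, and $I(A)=0$.
\end{proof}

\section{Equidistribution}

The irreducible characters of $\SU(N)$ are the $s_\lambda$, where $\lambda\in\Z^N$ is dominant and taken modulo $(1,\dots,1)$. For $K=\SU(N)$, $\SO(N)$ or $\USp(N)$, with $N\geq4$ even, the integral $\int_Ks_\lambda$ is $0$ or $1$ \cite[Chapter 12]{GW09}. Call $\lambda$ \emph{spherical} if it is $1$. For $\SU(N)$ this means that all $\lambda_j$ are equal. For $\SO(N)$ it means that all $\lambda_j$ have the same parity. For $\USp(N)$ it means that $\lambda_{2j-1}=\lambda_{2j}$ for all $j$.

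\begin{thm}\label{thm:main}
For all dominant weights $\lambda^1,\dots,\lambda^t$,
\[
\Av\Bigl(\prod_is_{\lambda^i}(\Theta_{r_i}(\pi))\Bigr)=\prod_i\int_{K_{r_i}}s_{\lambda^i}(k)\,dk+O(Q^{-1/2}).
\]
\end{thm}

\begin{proof}
Represent the $\lambda^i$ by partitions, so that the left side is the average of a monomial. If some $\lambda^i$ is not spherical, the assertion follows from Theorems \ref{thm:trace} and \ref{thm:vanishing}.

Suppose that all $\lambda^i$ are spherical. We argue by induction on $\sum_{i,j}(\lambda^i_j-\lambda^i_{N_{r_i}})$. If this is $0$, both sides equal $1$. Otherwise some $\nu=\lambda^i$ is not constant, so $r_i$ is self-dual. Choose $j$ with $\nu_j>\nu_{j+1}$; for $\USp$ this $j$ is even. Let $(\varepsilon_l)$ be the standard basis, and put
\[
\eta=\nu-\varepsilon_j,\qquad\nu'=\begin{cases}\nu-2\varepsilon_j&\text{for $\SO$,}\\ \nu-\varepsilon_{j-1}-\varepsilon_j&\text{for $\USp$.}\end{cases}
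\]
Both weights are dominant. As $\Tr\Theta_{r_i}(\pi)$ is real, Pieri's rule gives
\[
\sum_ls_{\eta+\varepsilon_l}(\Theta_{r_i}(\pi))=\sum_ls_{\eta-\varepsilon_l}(\Theta_{r_i}(\pi)),
\]
where only dominant weights are kept. The only spherical weight on the left is $\nu$, and the only one on the right is $\nu'$. Multiply by the remaining factors and average. By the non-spherical case, replacing $\nu$ by $\nu'$ changes the average by $O(Q^{-1/2})$. The induction hypothesis applies to $\nu'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro} and Corollary \ref{cor:intro}]
The exceptional proportion was bounded in Proposition \ref{prop:average}. The products of characters in Theorem \ref{thm:main} span the polynomial class functions on $\prod_i\SU(N_{r_i})$, and these are dense in the continuous class functions. This proves the theorem, and also part (2) of the corollary. For part (1), the tuples with a repeated eigenvalue, or with the eigenvalue $1$, form a closed set. It has Haar measure zero in $\prod_iK_{r_i}$, because each $N_{r_i}$ is even.
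\end{proof}

\section{Discussion of the hypotheses}

Condition \eqref{eq:star} enters through Lemma \ref{lem:kuz}, which is applied in Proposition \ref{prop:mass} and Corollary \ref{cor:wick}, and through the bound $N_r\geq32$. We have not tried to optimize it. It does not restrict the double limit of \cite{KS99}, in which $r$ is fixed and $g\to\infty$ after $m\to\infty$. Their results on classical groups of growing size therefore give the predicted spacing and low-lying zero statistics for our families in that limit.

Our error terms are not uniform in the curve, so we prove nothing about $g\to\infty$ over a fixed field. We also do not treat ramified families or groups other than $\PGL_n$. The argument of Sections 4 to 6 would need Hecke functors which preserve purity across the ramified points, and one constructible eigensheaf which pairs nontrivially with $\cF$.

\end{document}
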